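# The optimal ratio for size-constrained submodular maximization, in logarithmically many rounds and linearly many queries

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the maximization of a nonnegative, possibly non-monotone, submodular function over subsets of at most $k$ out of $n$ elements. The best ratio known with polylogarithmic adaptivity was $1/e-\varepsilon$. Let $\alpha^*$ be the optimal ratio for sequential algorithms that make subexponentially many value queries; it is known that $0.4633<\alpha^*<0.4706$. We achieve $\alpha^*-\varepsilon$ with $O_\varepsilon(\log(en/k))$ adaptive rounds and $O_\varepsilon(n)$ queries. We also give an explicit combinatorial algorithm with ratio $4/9-\varepsilon$ and the same asymptotic bounds.

## 1. Introduction

Let $f:2^N\to\mathbb R_{\ge0}$ be submodular, with $|N|=n$ and $1\le k\le n$. Put $\mathrm{OPT}=\max_{|S|\le k}f(S)$. An algorithm accesses $f$ through value queries. A *round* is a batch of queries that depend only on answers from earlier rounds. We count queries and rounds, and arithmetic on reals is exact. All ratios hold in expectation.

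### Previous results

Chen, Chen and Kuhnle [10] gave a combinatorial parallel algorithm with ratio $1/e-\varepsilon$, matching the continuous algorithm of Ene and Nguyen [12]. To our knowledge, no better ratio was known with polylogarithmic adaptivity. Nor was one known with $O(n)$ queries for all $k$, even sequentially.

| Algorithm ($\varepsilon$ fixed) | Ratio | Rounds | Queries |
|---|---|---|---|
| Buchbinder–Feldman–Schwartz [9] | $1/e-\varepsilon$ | $k$ | $O(n)$ |
| Tukan–Mualem–Feldman [17] | $0.385-\varepsilon$ | sequential | $O(n+k^2)$ |
| Ene–Nguyen [12] | $1/e-\varepsilon$ | $O(\log n)$ | polynomial |
| Chen–Chen–Kuhnle [10] | $1/e-\varepsilon$ | $O(\log n\log k)$ | $O(n\log n\log k)$ |
| **Theorem 1** | $\alpha^*-\varepsilon$, with $\alpha^*>0.4633$ | $O(\log(en/k))$ | $O(n)$ |

Larger ratios are known for sequential algorithms with polynomially many queries. Buchbinder and Feldman [7] obtained $0.401$, Aggarwal and Lu [2] obtained $4/9-\varepsilon$, and Aggarwal and Du [1] obtained $0.463378$. The last preprint has also appeared with the coefficient $2\sqrt3-3\approx0.4641$.

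On the negative side, Feige, Mirrokni and Vondrák [13] showed that any constant ratio above $1/2$ needs exponentially many queries. Feldman and Kuhnle [14] lowered this bound to $8/17$, and [2] gives the slightly smaller hardness bound $0.47044$.

### New results

Let $\alpha^*$ be the supremum of all $\alpha$ such that some randomized algorithm makes $2^{o(n)}$ queries and has ratio $\alpha$ on every instance. Such an algorithm may be fully sequential, query sets of any size, and use unlimited computation. By [1, 14], $0.4633<\alpha^*\le 8/17$. Our proofs use only $\alpha^*\le1/2$. Put $\Lambda=\ln(en/k)$.

**Theorem 1.** *For every $\varepsilon>0$ there are a constant $c(\varepsilon)$ and a randomized algorithm with the following guarantee. On every instance it uses at most $c(\varepsilon)\Lambda$ rounds and $c(\varepsilon)n$ queries, and it returns a set of size at most $k$ with expected value at least $(\alpha^*-\varepsilon)\mathrm{OPT}$.*

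**Theorem 2.** *There is an explicit algorithm with ratio $4/9-\varepsilon$ that uses $\mathrm{poly}(1/\varepsilon)\Lambda$ rounds and $\mathrm{poly}(1/\varepsilon)n$ queries. When $k$ is below a fixed polynomial in $1/\varepsilon$, it makes $2^{\mathrm{poly}(1/\varepsilon)}$ additional queries.*

For fixed $\varepsilon$, both theorems improve the ratio, the adaptivity and the query complexity of [10]. Theorem 1 also inherits every improvement of the sequential ratio.

Its resource bounds are nearly tight in the worst case over $k$. A constant ratio needs $\Omega(n)$ queries already for $k=1$. With polynomially many queries it needs $\Omega(\log n/\log\log n)$ rounds [5].

We do not determine $\alpha^*$, and $c(\varepsilon)$ is very large. The algorithm of Theorem 1 contains a finite table of probabilities, depending only on $\varepsilon$, whose existence we prove by a minimax argument.

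### Method

Section 3 reduces the problem to constructing a *linearizer*. This is a bounded and cheaply sampled form of the upper-linearizability inequality of Pedramfar and Aggarwal [15]. Section 4 gives an explicit linearizer with coefficient $4/9$.

Section 5 gives one with coefficient $\alpha^*$. We show that an instance on which finitely many first-order tests make no progress can be turned into an instance that is hard for *all* algorithms. Duality then yields a random test that always makes enough progress. Attaining a threshold without knowing its value is in the spirit of Raghavendra [16].

## 2. Preliminaries

Write $f(i\mid S)=f(S\cup\{i\})-f(S)$ and $\partial_if(S)=f(i\mid S\setminus\{i\})$. Put $t^\pm=\max(\pm t,0)$, $a(S)=\sum_{i\in S}a_i$, and
$$P=\Big\{x\in[0,1]^N:\sum_i x_i\le k\Big\}.$$
Note that $k\le n/\Lambda$. Let $\operatorname{trim}(Y)$ be a uniformly random subset of $Y$ of size $\min(k,|Y|)$. We use four standard facts.

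* **(F1)** $\sum_i f(i\mid S)^-\le f(S)$. Indeed, adding all elements with negative marginal leaves a nonnegative value.
* **(F2)** If a random set $R$ contains each element with probability at most $p$, then $\mathbb Ef(S\cup R)\ge(1-p)f(S)$ [8, Lemma 2.2].
* **(F3)** $\mathbb Ef(\operatorname{trim}Y)\ge f(Y)-(|Y|-k)^+\,\mathrm{OPT}/k$. Indeed, the mean value of a random $s$-subset is concave in $s$. So for $|Y|>k$ we have $f(Y)\le(|Y|/k)\,\mathbb Ef(\operatorname{trim}Y)$, while $\mathbb Ef(\operatorname{trim}Y)\le\mathrm{OPT}$.
* **(F4)** If elements are added to a set one at a time, the positive parts of any $k$ of their marginals sum to at most $\mathrm{OPT}$. Indeed, those with positive marginal form a feasible set of at least that value.

## 3. From linearizers to parallel algorithms

A *normalized instance* is a nonnegative submodular $f$ together with known weights $a_i>0$ such that
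$$f(\emptyset)\le1,\qquad f(i\mid\emptyset)\le a_i,\qquad \langle a,x\rangle\le1\ \text{ for all }x\in P.$$
Its optimum is at most $2$.

**Definition.** Let $B\ge1$. An *$(\alpha,\eta,B)$-linearizer* is a randomized procedure that receives a normalized instance with $k\ge B$ and a point $x\in P$. It defines a set $X$ with $|X|\le k$ and a vector $g$ with $|g_i|\le Ba_i$, such that
$$\alpha f(O)\le\mathbb Ef(X)+\mathbb E\langle g,\mathbf 1_O-x\rangle+\eta\qquad\text{whenever }|O|\le k.\tag{1}$$
For any given $I\subseteq N$, it computes $X$ and $(g_i)_{i\in I}$ in two rounds, with at most $B(k+|I|)$ queries in expectation.

**Proposition 3.** *Let $\alpha\le1/2$ and let $1/\varepsilon\ge10$ be an integer. An $(\alpha,\varepsilon^3,B)$-linearizer yields an algorithm with ratio $\alpha-O(\varepsilon)$, using $\mathrm{poly}(B/\varepsilon)\Lambda$ rounds and $\mathrm{poly}(B/\varepsilon)n$ queries. If $k<\max(B,\varepsilon^{-2})$, it makes $2^{\mathrm{poly}(B/\varepsilon)}$ additional queries.*

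Throughout this section, $O$ is optimal and $\mathrm{OPT}>0$.

### 3.1 Small budgets

Suppose $k<\max(B,\varepsilon^{-2})$. We use an idea of Alaluf et al. [3]. If $n\le k/\varepsilon$, search exhaustively. Otherwise run $k$ steps of greedy $1/\varepsilon$ times, each time on the elements not yet chosen. Let $U$ be the union of the runs. Find the best feasible subset of $U$ exhaustively.

Let $S_j$ consist of the first $|O\setminus U|$ elements of run $j$. Every element of $O\setminus U$ was available at every step, so $\sum_{i\in O\setminus U}f(i\mid S_j)\le f(S_j)$. Hence
$$f(O\cup S_j)\le f((O\cap U)\cup S_j)+f(S_j).$$
Both sets on the right are feasible subsets of $U$. The $S_j$ are disjoint, so averaging over $j$ and applying (F2) gives ratio $(1-\varepsilon)/2$. The resource bounds of Proposition 3 hold.

From now on, $k\ge\max(B,\varepsilon^{-2})$.

### 3.2 Removing large marginals

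The next lemma uses adaptive sequencing [4], with a threshold that scales with the accumulated value as in [11]. It needs no estimate of $\mathrm{OPT}$.

**Lemma 4.** *With $O(\Lambda)$ expected rounds and $O(n)$ expected queries, one can find random sets $S'\subseteq S$ such that:*

1. *$\mathbb Ef(O\cup S)\ge(1-O(\varepsilon))\mathrm{OPT}$.*
2. *$\mathbb E|S'|\le11\varepsilon k$, and $f(X\cup S')\ge f(X\cup S)-\varepsilon\,\mathrm{OPT}$ for every $X$.*
3. *The number $W=f(S)+\max_{|X|\le k}\sum_{i\in X}f(i\mid S)$ satisfies $\mathbb EW=O(\varepsilon^{-2})\mathrm{OPT}$.*

*Proof.* Put $m=\lfloor\varepsilon^2k\rfloor\ge1$. We grow $S$ as a list, allowing repetitions. Let $\Gamma(S)$ be the sum of the positive parts of the marginals along the list. Call $i$ *good for $S$* if $f(i\mid S)>\Gamma(S)/m$, and *bad* otherwise. A bad element stays bad as $S$ grows.

Start with $S$ empty and $V=N$. While $|V|>k$, perform the following two-round *stage*.

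* Draw $e_1,\dots,e_{8m}$ independently and uniformly from $V$. Call draw $t$ good if $e_t$ is good for the list $(S,e_1,\dots,e_{t-1})$.
* Append to $S$ the longest prefix, possibly empty, in which at least half of the draws are good.
* Delete from $V$ all elements that are bad for the new $S$.

Let $S_0$ be the list at the end of the loop. Let $R$ contain each element of the final $V$ independently with probability $\varepsilon$, and put $S=S_0\cup R$. Let $S'$ consist of $R$ and the last $10m/\varepsilon$ entries of $S_0$, or all of them if there are fewer.

*Progress.* In a given stage, let $\tau\ge0$ be the first time at which at most $7/8$ of $V$ is good for $(S,e_1,\dots,e_\tau)$. If $\tau\le8m$ and at least half of the first $\tau$ draws are good, then the stage keeps at most $7/8$ of $V$.

Up to time $\tau$, each draw is bad with conditional probability below $1/8$. Thus $7^{\#\text{bad}-\#\text{good}}$ is a supermartingale up to that time. So bad draws ever outnumber good ones by time $\tau$ with probability at most $1/7$.

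Call a draw *high* if its marginal is at least the $\lceil|V|/2\rceil$-th largest current marginal in $V$. Each draw is high with conditional probability at least $1/2$. If $\tau>8m$, every high draw has marginal greater than $\Gamma(S,e_1,\dots,e_{8m})/m$, so there are fewer than $m$ high draws. By binomial domination and Chebyshev's inequality, this has probability at most $2m/(3m)^2\le2/9$.

Each stage therefore keeps at most $7/8$ of $V$ with conditional probability greater than $1/2$. Hence the expected number of stages is $O(\Lambda)$. Summing over stages also gives
$$\mathbb E\sum|V|=O(n),\qquad \mathbb E\sum 1/|V|=O(1/k).$$
This proves the resource bounds.

*Property 1.* Track $\min\{f(O\cup\cdot),\mathrm{OPT}\}$ along the draws of a stage. If $f(O\cup\cdot)$ drops from $\phi>0$ to $\phi-d$, the tracked quantity drops by at most $\mathrm{OPT}\cdot d/\phi$. By (F1), the expected positive part of its drop is at most $\mathrm{OPT}/|V|$ per draw. The total expected drop is therefore $O(m/k)\mathrm{OPT}$. Now apply (F2) to $R$.

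*Property 2.* Call an entry of $S_0$ *old* if $\Gamma\le\varepsilon\,\mathrm{OPT}$ just after it is appended. The stage containing the first non-old entry appends at most $8m$ entries. Each good entry of a later stage has marginal greater than $\varepsilon\,\mathrm{OPT}/m$. By (F4), there are fewer than $m/\varepsilon$ such entries.

The non-old entries thus form a suffix of length at most $8m+2m/\varepsilon\le10m/\varepsilon\le10\varepsilon k$. So all elements of $S\setminus S'$ are old. Adding them to $X\cup S'$ in list order gains at most $\varepsilon\,\mathrm{OPT}$. Also $\mathbb E|R|\le\varepsilon k$.

*Property 3.* There are at most $k$ non-old entries, so (F4) gives $\Gamma(S_0)\le2\,\mathrm{OPT}$ and $f(S)\le4\,\mathrm{OPT}$. Every element deleted from $V$ has $f(i\mid S)\le2\,\mathrm{OPT}/m$.

For the final $V$, add $R$ in a fixed order. Membership of $i$ in $R$ is independent of the earlier choices, so (F4) and submodularity give
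$$\mathrm{OPT}\ge\varepsilon\,\mathbb E\sum_{i\in V}f(i\mid S)^+.$$
These bounds prove property 3. ∎

### 3.3 Mirror ascent with few queries

**Lemma 5.** *Let $\eta\le1$. On a normalized instance with $k\ge B$, an $(\alpha,\eta,B)$-linearizer yields a feasible set $X$ with $\mathbb Ef(X)\ge\alpha f(O')-4\eta$ for every feasible $O'$. This takes $\mathrm{poly}(B/\eta)\Lambda$ rounds and $\mathrm{poly}(B/\eta)n$ expected queries.*

*Proof.* We use entropy plus a logarithmic barrier, a regularizer from the bandit literature [6]. Put
$$\beta=\frac{k\Lambda}n,\qquad\psi(z)=z\ln z-\beta\ln z,\qquad \pi(z)=\frac z{z+\beta}.$$
Then $\psi''(z)=1/(z\pi(z))$. Define
$$d(u,z)=\psi(u)-\psi(z)-\psi'(z)(u-z),\qquad D(u,x)=\sum_ia_i\,d(u_i,x_i),$$
and set
$$\lambda=\frac{\eta}{4B^2},\qquad\nu=\frac{\eta}{2B},\qquad T=\Big\lceil\frac{\Lambda(2+\ln(1/\nu))}{\lambda\eta}\Big\rceil.$$

Start at $x^1=(k/n)\mathbf 1$. At step $t$, put each $i$ into a set $I$ independently with probability $\pi(x_i^t)$. Run the linearizer at $x^t$ with fresh randomness, which defines $X^t$ and $g^t$. Set
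$$\hat g_i=\frac{g_i^t\,\mathbf 1[i\in I]}{\pi(x_i^t)},\qquad x^{t+1}=\arg\max_{x\in P}\big\{\lambda\langle\hat g,x\rangle-D(x,x^t)\big\}.$$
The barrier keeps all coordinates positive. Return $X^t$ for a uniformly random $t\le T$.

We have $\mathbb E|I|\le k/\beta=n/\Lambda$. Each step therefore makes at most $2Bn/\Lambda$ queries in expectation, which gives the resource bounds.

Put $c_i=\lambda\hat g_i/a_i$. For every positive $u\in P$, first-order optimality of $x^{t+1}$ gives
$$\lambda\langle\hat g,u-x^t\rangle\le D(u,x^t)-D(u,x^{t+1})+\sum_ia_i\max_{z>0}\{c_i(z-x_i^t)-d(z,x_i^t)\}.\tag{2}$$

Fix $i$ and write $x=x_i^t$. We have $|c_i|\le\lambda B/\pi(x)\le x\psi''(x)/4$, and $\psi''\ge\psi''(x)/4$ on $(0,2x]$. So the maximum in (2) is attained in $(0,2x]$, and it is at most $2c_i^2/\psi''(x)=2c_i^2x\pi(x)$. Conditionally on $x^t$, we have $\mathbb Ec_i^2\le\lambda^2B^2/\pi(x)$. The last sum in (2) thus has expectation at most $2\lambda^2B^2$.

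Take $u=(1-\nu)\mathbf 1_{O'}+\nu x^1$. With $z=k/n$,
$$d(u_i,z)=u_i\ln\frac{u_i}z-u_i+z+\beta\Big(\frac{u_i}z-1-\ln\frac{u_i}z\Big)\le(2\Lambda-1)u_i+z+\Lambda z\ln\frac1\nu.$$
Hence $D(u,x^1)\le\Lambda(2+\ln(1/\nu))$. Also $|\langle g^t,u-\mathbf 1_{O'}\rangle|\le2\nu B=\eta$.

Since $\hat g$ is conditionally unbiased for $g^t$, summing (2) gives
$$\frac1T\sum_t\mathbb E\langle g^t,\mathbf 1_{O'}-x^t\rangle\le3\eta.$$
Now average (1) over $t$. ∎

*Proof of Proposition 3.* Apply Lemma 4 and compute $W$ in one more round. If $W=0$, then $f(O\cup S)=0$, and we take $X=\emptyset$. Otherwise
$$\tilde f(X)=\frac{f(X\cup S)}{2W},\qquad a_i=\frac{\max\{f(i\mid S),W/k\}}{2W}$$
is a normalized instance. Apply Lemma 5 to it with $\eta=\varepsilon^3$. Then
$$\mathbb Ef(X\cup S)\ge\alpha\,\mathbb Ef(O\cup S)-8\varepsilon^3\,\mathbb EW\ge(\alpha-O(\varepsilon))\mathrm{OPT}.$$
Return $\operatorname{trim}(X\cup S')$. By property 2 and (F3), this loses $O(\varepsilon)\mathrm{OPT}$.

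Finally, abort and return $\emptyset$ if the rounds or the queries would exceed $1/\varepsilon$ times the bound on their expectation. By Markov's inequality, this loses at most $2\varepsilon\,\mathrm{OPT}$. ∎

## 4. An explicit linearizer with coefficient 4/9

The map $z\mapsto z/(1+z)$ and the ordered comparison below are due to Aggarwal and Lu [2]. Their comparison vector need not satisfy $|g_i|\le Ba_i$. We obtain this bound by discarding certain elements.

Let $\eta\le1/3$, $L=\eta^{-2}$ and $k\ge L$. Given $x\in P$, put
$$z=(1-\eta)x,\qquad p_i=\frac{z_i}{1+z_i},\qquad w_i=z_i(1-z_i).$$
Number the elements so that $w_1\le\dots\le w_n$. For a set $Q$, define
$$Q_i^-=Q\cap[i],\qquad Q_i^+=Q_i^-\cup\{i+1,\dots,n\},$$
$$u_i(Q)=\partial_if(Q_{i-1}^-),\qquad l_i(Q)=\partial_if(Q_{i-1}^+).$$
Since $f\ge0$ and $w_n\le1/4$, summation by parts gives, for every $Q$,
$$\sum_iw_i\,[f(Q_i^+)-f(Q_{i-1}^+)]\le f(Q)/4.\tag{3}$$

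**The procedure.** Let $R$ contain each $i$ independently with probability $p_i$. Put $Z=\{i:l_i(R)<-La_i\}$, $Q=R\setminus Z$ and $X=\operatorname{trim}(Q)$. Define
$$g_i=\begin{cases}a_i,&i\in Z,\\(1-p_i)u_i(Q)+p_il_i(Q),&i\notin Z.\end{cases}$$
For $i\notin Z$ we have $-La_i\le l_i(R)\le l_i(Q)\le u_i(Q)\le a_i$. Thus $|g_i|\le La_i$ for all $i$.

One round computes $l_i(R)$ for $i\in R\cup I$. A second round computes $g_i$ for $i\in I$. Together they use at most $2|R|+6|I|$ queries.

**Analysis.** Fix a feasible $O$. Put $o=\mathbf 1_O$, $O_i=Q_i^-\cup(O\setminus[i])$, and
$$D_i=f(O_{i-1})-f(O_i)-[f(Q_i^-)-f(Q_{i-1}^-)]-w_i[f(Q_i^+)-f(Q_{i-1}^+)].$$
By telescoping and (3), $\sum_iD_i\ge f(O)-\frac94f(Q)$.

Condition on $R\cap[i-1]$. This determines whether $i\in Z$. It also determines $l=l_i(Q)$, $u=u_i(Q)$ and $c=\partial_if(O_{i-1})$, which satisfy $l\le c\le u$.

If $i\notin Z$, the identity $z_i(1-p_i)=p_i$ gives
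$$\begin{aligned}\mathbb ED_i&=(o_i-p_i)c-p_iu+(1-z_i)p_il\\&\le o_i(1-p_i)u-(1-o_i)p_il-p_iu+(1-z_i)p_il=(o_i-z_i)g_i.\end{aligned}$$
If $i\in Z$, then $D_i=o_ic+w_il\le(o_i-z_i)g_i+2z_ia_i$.

It remains to bound the extra term. Apply (3) to $R$ and use $\mathbb Ef(R)\le2$ to get
$$\sum_iw_i(1-p_i)\,\mathbb E[-l_i(R)]\le\tfrac12.$$
Since $l_i(R)\le a_i$, it follows that $\sum_iw_i(1-p_i)\,\mathbb E\,l_i(R)^-\le3/2$. As $w_i(1-p_i)\ge\eta z_i/2$, we obtain
$$\mathbb E\sum_{i\in Z}z_ia_i\le\frac3{\eta L}=3\eta.$$
Moreover $g\le a$, so $\langle g,o-z\rangle\le\langle g,o-x\rangle+\eta$. Altogether,
$$f(O)\le\tfrac94\,\mathbb Ef(Q)+\mathbb E\langle g,o-x\rangle+7\eta.$$

Finally $\mathbb E(|R|-k)^+\le\sqrt k$, so trimming loses at most $2\eta$ by (F3). Thus $(X,\frac49g)$ is a $(4/9,6\eta,\eta^{-2})$-linearizer. Proposition 3 now proves **Theorem 2**. ∎

## 5. A linearizer with the optimal coefficient

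### 5.1 Templates and tests

Fix $\eta$ such that $1/\eta\ge10$ is an integer, and put $\xi_j=(1-\eta)^j$. For an integer $r\ge1$, put
$$\sigma=\frac{\eta^2\xi_r}{r+1}.$$
Lemma 6 will fix integers $C\ge1/\sigma$ and $1/\delta$ as functions of $(\eta,r)$. Put $M=10C/\sigma^2$.

Let $\Omega=[0,1]^r\times[0,1]^r\times[0,C]$. We write its points as $(p,q,v)$, or as $(w,v)$ with $w=(p,q)$. A point with $p=q$ is *diagonal*. Variable subscripts denote partial derivatives, and a subscript $w$ stands for any one coordinate of $w$. A smooth function is *DR* if all its second partials, including the pure ones, are nonpositive. Define
$$\operatorname{cal}_jA=(1-\xi_j)A_{p_j}-\xi_jA_{q_j}.$$

The intended meaning is as follows. Class $j$ consists of the elements with $x_i\approx\xi_j$. Its optimal and non-optimal elements are sampled at rates $p_j$ and $q_j$. Elements with tiny $x_i$ are sampled at rate $vx_i$. The function $A$ is the expected value of the sample, and $\Delta$ is the gain from adding the tiny optimal elements.

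**Definition.** A *template* is a tuple $(A,\Delta,b,V)$, consisting of two polynomials and two real numbers, that satisfies the following on $\Omega$.

* **(T1)** $A$ and $A+\Delta$ are nonnegative and DR, $\Delta$ is nonincreasing in every variable, and $A_v\ge-1/C$.
* **(T2)** $-b\le\Delta\le1$, and both $|\Delta_w|$ and $(v+1)|\Delta_v|$ are at most $(1+b)/\sigma$.
* **(T3)** $A$, $\Delta$ and their first and second partials have absolute value at most $M$.
* **(T4)** $V\le2$ and $(A+\Delta)(\mathbf 1,\mathbf 0,0)\ge V-9\eta-\eta b$.

Templates form a convex set. A *grid point* is a pair $(y,v)\in[0,1]^r\times[0,C]$ whose coordinates are multiples of $\delta$. The *tests* are the following finitely many affine functionals of a template, where $1\le j\le r$ and $(y,v)$ is a grid point:
$$0,\qquad b-\frac1{2C},\qquad\pm\operatorname{cal}_jA(y,y,v),\qquad(\Delta-A_v)(y,y,v)-3\sigma.$$

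A *profile* is a vector $\mu=(\mu_0,\dots,\mu_r)$ of positive multiples of $\eta/(r+1)$ with sum $|\mu|\le1+\eta$. There are finitely many profiles. A pair $(y,v)\in[0,1]^r\times[0,\infty)$ is *$\mu$-feasible* if
$$\mu_0v+\sum_{j\ge1}\mu_jy_j/\xi_j\le|\mu|.$$
This implies $v\le v_{\max}:=2(r+1)/\eta$. Note that $\sigma v_{\max}\le2\eta$.

**Lemma 6.** *For every $(\eta,r)$ there are $C$ and $\delta$ with the following property. If all tests of a template are at most $\delta$, then for every profile $\mu$ some $\mu$-feasible grid point satisfies*
$$A(y,y,v)\ge\alpha^*V-20\eta.$$

**Corollary 7.** *For every profile $\mu$ there is a distribution $\mathcal D_{r,\mu}$ on pairs consisting of a $\mu$-feasible grid point $(y,v)$ and a test $\mathsf T$, such that every template satisfies*
$$\mathbb E_{\mathcal D_{r,\mu}}\big[A(y,y,v)+\mathsf T/\delta\big]\ge\alpha^*V-20\eta.\tag{4}$$

*Proof of the corollary.* For each template, some pair makes $A(y,y,v)+\mathsf T/\delta-\alpha^*V+20\eta$ nonnegative. If all tests are at most $\delta$, use Lemma 6 and the test $0$. Otherwise use a test exceeding $\delta$ and the point $(\mathbf 0,0)$, noting that $A\ge0$ and $\alpha^*V\le1$.

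These finitely many affine functionals therefore map the templates to a convex set that misses the open negative orthant. A separating hyperplane has a nonnegative normal. Scaling that normal to have sum one gives the distribution. ∎

### 5.2 Proof of Lemma 6

We turn the template into a hard instance. Steps 3–5 adapt Vondrák's symmetry-gap construction [18], with the tests taking the place of a symmetry group.

We choose $C$ large, then an auxiliary $h\le1$ small, and finally $\delta$ small. Constants in $O_r(\cdot)$ depend only on $(\eta,r)$. Those in $O_C(\cdot)$ may also depend on $C$, and those in $O_h(\cdot)$ on both $C$ and $h$. None depends on the template, the profile or $\delta$.

Take $C\ge2v_{\max}+2$ and $\delta\le1/(2C)$. The test for $b$ gives $b\le1/C$, so
$$-1/C\le\Delta\le1,\qquad|\Delta_w|\le2/\sigma,\qquad(v+1)|\Delta_v|\le2/\sigma.\tag{5}$$
By (T3) and the remaining tests, for small $\delta$ every diagonal point satisfies
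$$|\operatorname{cal}_jA|=O_C(\delta),\qquad A_v-\Delta\ge-4\sigma.\tag{6}$$

We introduce a variable $u\in[0,1]$ and let $v$ range over $[0,\infty)$. Call a smooth function of $(w,u,v)$ *nearly DR* if it is independent of $u$ and $v$ in the region $v\ge C+3$, and its second partials have the following upper bounds:

* $O_r(C^{-1})$ when one variable is a coordinate of $w$ and the other is $u$ or $v$;
* $O_r(C^{-2})$ in all other cases.

**Step 1: extend to all $v\ge0$.** Fix a smooth nonincreasing $\pi_0:\mathbb R\to[0,1]$ that equals $1$ on $(-\infty,1/2]$ and $0$ on $[1,\infty)$. Put $\pi(v)=\pi_0(v/C)$ and
$$A^0(w,v)=\pi(v)A(w,v)-\int_0^v\pi'(t)A(w,t)\,dt,\qquad\Delta^0=\pi\Delta.$$
Thus $A^0(w,v)$ is a weighted average of values $A(w,t)$ with $t\le C$, and $A^0_v=\pi A_v$. The function $J=A^0+u\Delta^0$ is nonnegative. By (T1) it satisfies $J_{ww'}\le0$, $J_{uw}\le0$ and $J_{uu}=0$. Its other second partials are
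$$\begin{aligned}
J_{wv}&=\pi\,(A+u\Delta)_{wv}+u\pi'\Delta_w,\\
J_{uv}&=\pi\Delta_v+\pi'\Delta,\\
J_{vv}&=\pi\,(A+u\Delta)_{vv}+\pi'A_v+2u\pi'\Delta_v+u\pi''\Delta.
\end{aligned}$$
In each line the first term is nonpositive. We have $-O(1/C)\le\pi'\le0$ and $|\pi''|=O(C^{-2})$, and both vanish outside $[C/2,C]$. So (5) and $A_v\ge-1/C$ show that $J$ is nearly DR.

Let $A^1$ and $\Delta^1$ be the averages of $A^0(w,v+t)$ and $\Delta^0(w,v+t)$ over $t\in[0,\eta/(2M)]$. Put $s=A^1_v-\Delta^1$. Then:

* $A^1+u\Delta^1$ is nonnegative and nearly DR.
* For $v\ge C$, we have $A^1_v=\Delta^1=s=0$.
* At diagonal points, $|\operatorname{cal}_jA^1|=O_C(\delta)$ and $s\ge-4\sigma$, by (6).
* For $v\le v_{\max}$, both $|A^1-A|$ and $|\Delta^1-\Delta|$ are at most $\eta/2$.
* $A^1$, $\Delta^1$, $s$ and their first and second partials are $O_C(1)$ in absolute value. For $s$, this holds because $A^1_v$ is a difference quotient of $A^0$.

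**Step 2: equalize the derivatives in $u$ and $v$.** Fix smooth functions $\varphi$ and $\kappa$ as follows.

* $0\le\varphi'\le1$ and $\varphi\ge-5\sigma$, and $\varphi(t)=t$ for $t\ge-4\sigma$.
* $\kappa$ is concave and nondecreasing, $\kappa(t)=t$ for $t\le C+1$, and $\kappa$ is constant for $t\ge C+2$.

Put $\rho(u)=h(1-e^{-u/h})$ and
$$G(w,u,v)=A^1+u\Delta^1+\rho(u)\varphi(s)+5\sigma\kappa(v+\rho(u)).$$
The last two terms have a nonnegative sum, so $G\ge A^1+u\Delta^1\ge0$. For $v\ge C+2$, the function $G$ is independent of $u$ and $v$.

We check that $G$ is nearly DR. First,
$$G_{uu}\le\rho''\,(\varphi(s)+5\sigma\kappa')\le0,$$
because either $v\le C$ and $\kappa'=1$, or $v>C$ and $s=0$. Next, if $t$ is $v$ or a coordinate of $w$, then
$$G_{ut}\le(1-\rho'\varphi')\,\Delta^1_t+\rho'\varphi'\,A^1_{vt}.$$
This is a convex combination of two quantities that obey the required bound. The remaining second partials exceed those of $A^1+u\Delta^1$ by at most $O_C(h)$. Choose $h$ so that this excess is at most $C^{-2}$.

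Since $\rho(0)=0$ and $\rho'(0)=1$, at points with $p=q$ and $u=0$ we have
$$G_u=G_v,\qquad|\operatorname{cal}_jG|=O_C(\delta).\tag{7}$$
Writing the arguments as $(p,q,u,v)$, we also have
$$G(\mathbf 1,\mathbf 0,1,0)\ge V-11\eta,\qquad G(y,y,0,v)\le A(y,y,v)+11\eta\quad(v\le v_{\max}).\tag{8}$$

**Step 3: hide the optimal elements.** Put
$$y_j=\xi_jp_j+(1-\xi_j)q_j,\qquad z=u+v,\qquad\bar G(p,q,u,v)=G(y,y,0,z).$$
By the chain rule, $\bar G$ is nearly DR. Let $D=G-\bar G$. At points with $p=q$ and $u=0$, we have $D=0$ and
$$D_{p_j}=-D_{q_j}=\operatorname{cal}_jG,\qquad D_u=G_u-G_v,\qquad D_v=0.$$
By (7), $\|\nabla D\|=O_C(\delta)$ at these points.

Put $\omega(v)=\pi_0((v-C-1)/2)$. It equals $1$ for $v\le C+2$ and $0$ for $v\ge C+3$. Define
$$\ell=\big(\|p-q\|^2+\omega(v)^2u^2\big)^{1/2}.$$
The second partials of $D$ are $O_h(1)$ in absolute value, and $D$ is independent of $u$ wherever $\omega\ne1$. Taylor's theorem therefore gives
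$$|D|=O_h(\delta\ell+\ell^2),\qquad\|\nabla D\|=O_h(\delta+\ell).$$

Let $\chi=\pi_0(\ln\ell/\ln\delta)$, with $\chi=0$ when $\ell=0$. Then $\chi=0$ for $\ell\le\delta$, and $\chi=1$ for $\ell\ge\sqrt\delta$. In between,
$$\|\nabla\chi\|=O_r\Big(\frac1{\ell\ln(1/\delta)}\Big),\qquad\|\nabla^2\chi\|=O_r\Big(\frac1{\ell^2\ln(1/\delta)}\Big).$$
Put $\hat G=\bar G+\chi D=\chi G+(1-\chi)\bar G\ge0$. The product rule gives
$$\nabla^2\hat G=\chi\nabla^2G+(1-\chi)\nabla^2\bar G+O_h\big(1/\ln(1/\delta)\big).$$
Choose $\delta$ so that every entry of the error term is at most $C^{-2}$. Then $\hat G$ is nearly DR.

**Step 4: restore submodularity.** Put $Y=\sum_jy_j\in[0,r]$ and
$$Q=(1-e^{-z/C})(r+1-Y)+(r^2-Y^2)/C^2\ge0.$$
Every $Y_w$ is at least $\sigma$. For $t,t'\in\{u,v\}$, it follows that
$$Q_{ww'}\le-2\sigma^2/C^2,\qquad Q_{wt}\le-\sigma e^{-z/C}/C,\qquad Q_{tt'}\le-e^{-z/C}/C^2.$$
When $v\le C+3$ we have $z\le2C$. Hence there is $K=O_r(1)$ for which
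$$H=\hat G+KQ\qquad\text{and}\qquad\bar H=\bar G+KQ$$
are both nonnegative and DR.

Because $K$ does not depend on $C$, we may take $C$ so large that $KQ\le\eta$ whenever $z\le v_{\max}$. The function $\bar H$ depends only on $(y,z)$, and $H=\bar H$ wherever $\ell\le\delta$. By (8),
$$H(\mathbf 1,\mathbf 0,1,0)\ge V-11\eta,\qquad\bar H(y,z)\le A(y,y,z)+12\eta\quad(z\le v_{\max}).\tag{9}$$

**Step 5: the hard instance.** Put $\zeta=\delta/(8C)$. Let $m\to\infty$ through integers for which all sizes below are integers.

The ground set consists of disjoint blocks $B_0,\dots,B_r$, with $|B_0|=m\mu_0/\zeta$ and $|B_j|=m\mu_j/\xi_j$ for $j\ge1$. Its size is $\Theta(m)$. The budget is $m|\mu|$. In each block, choose a uniformly random subset $P_j$ of size $m\mu_j$.

Define $F(S)=H(p,q,u,v)$, where
$$p_j=\frac{|S\cap P_j|}{|P_j|},\quad q_j=\frac{|S\cap(B_j\setminus P_j)|}{|B_j\setminus P_j|},\quad u=\frac{|S\cap P_0|}{|P_0|},\quad v=\frac{|S\cap(B_0\setminus P_0)|}{|P_0|}.$$
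Define $\bar F$ in the same way from $\bar H$. Both set functions are nonnegative and submodular, since $H$ and $\bar H$ are nonnegative and DR.

We have $y_j=|S\cap B_j|/|B_j|$ and $z=|S\cap B_0|/(m\mu_0)$. So $\bar F$ does not depend on the hidden sets $P_j$, and $S$ is feasible exactly when $(y,z)$ is $\mu$-feasible. The optimum of $F$ is the same for every choice of hidden sets. It is at least $F(\bigcup_jP_j)\ge V-11\eta$.

Fix any set $S$. By Hoeffding's inequality for sampling without replacement, with probability $1-e^{-\Omega(m)}$ we have $\|p-q\|\le\delta/2$ and $u\le\zeta z+\delta/4$. If $v\le C+3$, this gives $u\le\delta/2$. Otherwise $\omega(v)=0$. In both cases $\ell\le\delta$, so $F(S)=\bar F(S)$.

Take any algorithm with $2^{o(m)}$ queries and ratio $\alpha>0$. Fix its random bits and run it on $\bar F$. By a union bound, with probability $1-o(1)$ the functions $F$ and $\bar F$ agree on all its queries and on its output. In that event it behaves identically on $F$. Therefore
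$$(\alpha-o(1))\,\mathrm{OPT}(F)\le\max_{(y,z)\ \mu\text{-feasible}}\bar H(y,z).$$
Let $m\to\infty$ and then $\alpha\to\alpha^*$. By (9), some $\mu$-feasible point satisfies $A(y,y,z)\ge\alpha^*(V-11\eta)-12\eta$.

Rounding this point down to the grid preserves feasibility. It changes $A$ by $O_C(\delta)$, which is at most $\eta$ for small $\delta$. Since $\alpha^*\le1/2$, Lemma 6 follows. ∎

### 5.3 The linearizer

Define $r_1=1<r_2<\cdots$ as follows. Given $r_s$, take $C_s$ and $\delta_s$ from Lemma 6, and choose $r_{s+1}>r_s$ with $\xi_{r_{s+1}}\le1/(6C_s^2)$. The algorithm's table consists of the distributions $\mathcal D_{r_s,\mu}$ for $s\le1/\eta$ and all profiles $\mu$.

We are given a normalized instance with $k\ge\eta^{-2}$ and a point $x\in P$.

**Classes.** Choose $s$ uniformly from $\{1,\dots,1/\eta\}$. Let $r,\sigma,C,\delta$ be the corresponding parameters, and put $\gamma=\xi_{r_{s+1}}$ and $L=3C/\eta^2$.

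* An element is *large* if $x_i\ge\xi_r$. It belongs to $N_j$ for the least $j\ge1$ with $\xi_j\le x_i$. Thus $1-\eta\le\xi_j/x_i\le1$.
* An element is *tiny* if $x_i<\gamma$. The tiny elements form $N_0$.
* All other elements are *ignored*. Each element is ignored for at most one value of $s$.

Let $\mu_j$ be the least positive multiple of $\eta/(r+1)$ that is at least $\sum_{i\in N_j}x_i/k$. Then $\mu$ is a profile.

**Random sets.** Form $U$ by including elements independently: each large element with probability $1-\eta$, and each tiny element $i$ with probability $Cx_i\le\eta$. Put
$$Z=\{i\text{ large}:\partial_if(U)<-La_i\},\qquad U'=U\setminus Z.$$
Draw $\theta$ uniformly from $[0,\sigma]$. The set $R(y,y,v)$ contains each $i\in U'$ independently, with probability
$$(1-2\sigma)y_j+\theta\quad(i\in N_j,\ j\ge1),\qquad\frac{(1-2\sigma)v+\theta(v+1)}C\quad(i\in N_0).\tag{10}$$

Order $N_0$ by nonincreasing $x_i$. For $i\in N_0$, let $c_i$ be the marginal of $i$ with respect to the union of $U$ and all earlier elements of $N_0$. In particular, $c_i=0$ if $i\in U$.

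**Test vectors.** Each test $\mathsf T$ has a random vector $g^{\mathsf T}$, given in the table. Here $R=R(y,y,v)$ is sampled at the grid point of the test. Unlisted entries are zero.

| Test $\mathsf T$ | Entries of $g^{\mathsf T}$ |
|---|---|
| $0$ | none |
| $b-\frac1{2C}$ | $\min(-c_i,La_i)$ for $i\in N_0$ |
| $\pm\operatorname{cal}_jA$ | $\pm(1-2\sigma)(\xi_j/x_i)\,\partial_if(R)$ for $i\in N_j\cap U'$ |
| $\Delta-A_v-3\sigma$ | $(\partial_if(R))^+$ for $i\in N_0$ |

Since $R\subseteq U$, every entry satisfies $|g_i^{\mathsf T}|\le La_i$.

**Output.** Draw $((y,v),\mathsf T)$ from $\mathcal D_{r,\mu}$, independently of $U$ and $\theta$. Put
$$X=\operatorname{trim}R(y,y,v),\qquad g=g^{\mathsf T}/\delta.$$
One round of at most $2|U|$ queries finds $U'$, and $\mathbb E|U|\le Ck$. A second round finds each requested $g_i$ with two queries. Thus the bounds on $g$ and on the queries hold with $B=\max_s3C_s/(\eta^2\delta_s)$.

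**Lemma 8.** *Fix $s$ and a feasible set $O$ with no ignored elements. There is a template with $V=f(O)$ and $A(y,y,v)=\mathbb Ef(R(y,y,v))$, such that every test satisfies*
$$\mathsf T\le\mathbb E\langle g^{\mathsf T},\mathbf 1_O-x\rangle.$$

*Proof.* The large elements have total weight at most $1/\xi_r\le C$. Hence $\mathbb E\,a(U)\le2C$ and $\mathbb Ef(U)\le3C$. The marginal $\partial_if(U)$ is independent of the event $i\in U$. So (F1) gives
$$\sum_i\Pr[i\notin U]\;\mathbb E(\partial_if(U))^-\le3C.$$
Restricting this sum to large elements and to tiny elements, respectively, gives
$$\mathbb E\,a(Z)\le\frac{3C}{\eta L}=\eta,\qquad\sum_{i\in N_0}x_i\,\mathbb E(\partial_if(U))^-\le6C\gamma\le\frac1C.\tag{11}$$

*The template.* Let $\tilde O$ contain each $i\in O\cap N_j$, $j\ge1$, with probability $\xi_j/x_i$, independently of everything else. Define $R=R(p,q,v)$ by (10), replacing $y_j$ by $p_j$ on $\tilde O$ and by $q_j$ outside $\tilde O$. At diagonal points this is the algorithm's random set, and $(U,R)$ is independent of $\tilde O$. Put
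$$O_{\rm bad}=\{i\in O\cap N_0:c_i<-La_i\},\qquad O_0=(O\cap N_0)\setminus(U\cup O_{\rm bad}).$$
Let $g^b$ be the vector in the second row of the table. Define
$$A=\mathbb Ef(R),\qquad\Delta=\mathbb E[f(R\cup O_0)-f(R)],\qquad b=\mathbb E\langle g^b,\mathbf 1_O-x\rangle+\frac1{2C}.$$

*Axiom (T1).* Condition on $(U,\theta,\tilde O)$. Then $A$ and $A+\Delta$ are multilinear extensions of nonnegative submodular functions, composed with a nondecreasing affine map. They are therefore nonnegative DR polynomials. Also $\Delta$ is nonincreasing, because $O_0\cap U=\emptyset$. Averaging preserves these properties.

Put $t_\theta=1-2\sigma+\theta\in[1-2\sigma,1]$. Differentiation gives
$$A_v=\sum_{i\in N_0}x_i\,\mathbb E[t_\theta\,\partial_if(R)\mid i\in U].$$
With all other random choices fixed, inserting $i$ into $U$ can only enlarge $Z$. It can thus only shrink $R\setminus\{i\}$ and increase $\partial_if(R)$. So each conditional expectation is at least the unconditional one. Using $R\subseteq U$ and (11), we get
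$$A_v\ge(1-2\sigma)\sum_{i\in N_0}x_i\,\mathbb E(\partial_if(R))^+-\frac1C.\tag{12}$$
In particular, $A_v\ge-1/C$.

*Axiom (T2).* Clearly $\Delta\le a(O)\le1$. Every partial sum of the $c_i$, in the order of $N_0$, is at least $-f(U)$. Summation by parts gives $\sum_{i\in N_0}x_ic_i\ge-\gamma f(U)$. Hence $\mathbb E\langle g^b,x\rangle\le3C\gamma\le1/(2C)$, and so
$$b\ge-\mathbb E\sum_{i\in O_0}c_i+L\,\mathbb E\,a(O_{\rm bad}).\tag{13}$$
For every $R\subseteq U$, submodularity gives $f(R\cup O_0)-f(R)\ge\sum_{i\in O_0}c_i$. Thus $\Delta\ge-b$.

For the derivative bounds, define $A^\circ$ and $\Delta^\circ$ like $A$ and $\Delta$, but with sampling probabilities $p_j$, $q_j$ and $v/C$. The arguments above show that $A^\circ$ and $A^\circ+\Delta^\circ$ are nonnegative and DR on $\Omega$, and that $\Delta^\circ$ is nonincreasing with values in $[-b,1]$. The functions $A$ and $\Delta$ are the averages of $A^\circ$ and $\Delta^\circ$ along the segment
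$$\Phi_\theta(w,v)=(1-2\sigma)(w,v)+\theta(\mathbf 1,v+1),\qquad0\le\theta\le\sigma.$$

Suppose a smooth function $F$ is nonincreasing in every variable and varies by at most $d$ on this segment. Integrating $-\frac{\partial}{\partial\theta}F(\Phi_\theta)$ gives
$$\mathbb E_\theta\Big[\sum_w|F_w(\Phi_\theta)|+(v+1)|F_v(\Phi_\theta)|\Big]\le d/\sigma.\tag{14}$$
For fixed $\theta$, the map $\Phi_\theta$ is affine, and its Jacobian is diagonal with entries in $[0,1]$. So (14), applied to $F=\Delta^\circ$, proves the rest of (T2).

*Axiom (T3).* Both $A^\circ$ and $A^\circ+\Delta^\circ$ take values in $[0,4C]$, and their first partials are at most $C$. Any coordinate of $\Phi_\theta$ can be increased by $\sigma$ without leaving $\Omega$. By concavity and nonnegativity, their first partials at $\Phi_\theta$ are therefore at least $-4C/\sigma$.

Apply (14) to each of these first partials. This bounds the second partials of $A$ and $A+\Delta$ by $5C/\sigma^2$ in absolute value. Axiom (T3) follows.

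*Axiom (T4).* Since $\sum_{i\in O_0}c_i\le1$, inequality (13) gives $\mathbb E\,a(O_{\rm bad})\le(b+1)/L\le\eta(b+1)$. Put $O^*=(\tilde O\cap U')\cup O_0\subseteq O$.

An element of $O\setminus O^*$ that is not in $O_{\rm bad}$ is large and outside $\tilde O$, large and outside $U$, in $Z$, or tiny and in $U$. Each of these four groups has expected weight at most $\eta$. Hence
$$\mathbb Ef(O^*)\ge f(O)-5\eta-\eta b.$$
At the point $(\mathbf 1,\mathbf 0,0)$, the set $R\cup O_0$ misses each element of $O^*$ with probability at most $2\sigma$. It contains each other element with probability at most $\sigma$. By (F2) and the bounds $a_i$ on the marginals, its conditional expected value is at least
$$(1-\sigma)f(O^*)-2\sigma\ge f(O^*)-4\eta.$$
This proves (T4).

*The tests.* The tests $0$ and $b-1/(2C)$ satisfy the claim with equality. At a diagonal point,
$$\operatorname{cal}_jA=(1-2\sigma)\,\mathbb E\sum_{i\in N_j\cap U'}\big(\mathbf 1[i\in\tilde O]-\xi_j\big)\,\partial_if(R).$$
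Here $\tilde O$ is independent of $(U,R)$, and
$$\Pr[i\in\tilde O]-\xi_j=(\xi_j/x_i)\big(\mathbf 1[i\in O]-x_i\big).$$
So the tests $\pm\operatorname{cal}_jA$ also satisfy the claim with equality.

For the last test, submodularity gives $\Delta\le\mathbb E\langle g^{\mathsf T},\mathbf 1_O\rangle$. Inequality (12), together with $\langle g^{\mathsf T},x\rangle\le1$ and $1/C\le\sigma$, gives $A_v\ge\mathbb E\langle g^{\mathsf T},x\rangle-3\sigma$. Subtracting proves the claim. ∎

### 5.4 Proof of Theorem 1

Let $O$ be any feasible set. Let $O^s$ be $O$ with the elements ignored for $s$ removed. Each element is ignored with probability at most $\eta$, so $\mathbb Ef(O^s)\ge f(O)-\eta$. The vector $g$ vanishes on ignored elements.

For each $s$, apply (4) to the template that Lemma 8 gives for $O^s$. Averaging over $s$ yields
$$\mathbb Ef(R(y,y,v))+\mathbb E\langle g,\mathbf 1_O-x\rangle\ge\alpha^*f(O)-21\eta.$$

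It remains to account for trimming. Fix $s$, $\theta$ and a $\mu$-feasible point $(y,v)$. The set $R(y,y,v)$ is contained in the set obtained by applying (10) to $U$ instead of $U'$. That larger set has independent coordinates, and its expected size is at most
$$\sum_{j\ge1}|N_j|(y_j+\sigma)+\sum_{i\in N_0}x_i(v+\sigma)\le k|\mu|+\frac{\sigma k}{\xi_r}\le(1+2\eta)k.$$
Hence $\mathbb E(|R|-k)^+\le2\eta k+\sqrt{2k}$. Since $k\ge\eta^{-2}$, (F3) shows that trimming loses at most $7\eta$.

We have constructed an $(\alpha^*,28\eta,B)$-linearizer in which $B$ depends only on $\eta$. Take $\eta=\varepsilon^3/28$, apply Proposition 3, and rescale $\varepsilon$. This proves **Theorem 1**. ∎
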